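# Escaping Points and Robust Tangencies of Cosine Hénon Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the automorphisms $(z,w)\mapsto(ae^z+ae^{-z}+cz+b-\delta w,\,z)$ of $\mathbb C^2$. They degenerate to the cosine family for $c=\delta=0$, and they include Chirikov's standard map with complex variables. We prove that for every complex $k\neq0$, the standard map has a compact hyperbolic basic set with a robust homoclinic tangency. We also show that homoclinic tangencies are dense in every nonconstant holomorphic family of these automorphisms, and that a generic map in such a family has infinitely many sinks if the family is dissipative. The proofs use the geometry that produces dynamic rays. The rays themselves survive in $\mathbb C^2$, together with the dimension paradox: their union has Hausdorff dimension $3$, while their ends have infinite volume.

**Contents.** 1. Introduction. 2. Shadowing and Hyperbolicity. 3. Dynamic Rays and Their End Leaves. 4. Tangencies in Every Family. 5. Critical Orbits of the Standard Map. 6. Robust Tangencies. 7. Epilogue: Hausdorff Dimension.

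## 1 Introduction

The escaping points of a cosine map $z\mapsto ae^z+be^{-z}$ were classified by Rottenfußer and Schleicher [RS]: up to exceptions caused by escaping critical values, they lie on curves to $\infty$, called dynamic rays, or are landing points of these curves. The rays have Hausdorff dimension $1$, while the escaping set has infinite area [McM]. This is a strong form of Karpińska's dimension paradox [K]; see also [S]. Rays and the paradox have since been established for large classes of entire functions [RRRS, Ba], and the survey [BR] describes the present state of the theory. In one variable, this structure coexists with much stability: a cosine map has at most two attracting cycles, and structurally stable maps are dense [EL].

We ask what becomes of this picture in two variables. The natural setting is that of transcendental Hénon maps, introduced by Arosio, Benini, Fornæss and Peters [ABFP]. We consider those built from a cosine map and an affine term, and call them *cosine Hénon maps*. The best known one is the standard map
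$$x_{n+1}-2x_n+x_{n-1}=k\sin x_n,$$
whose complex orbits were explored by Lazutkin and Simó [LS]. It turns out that the rays persist and that stability is lost for all parameters.

Our main result (Theorem 6.1) is that **for every $k\in\mathbb C\setminus\{0\}$, the complex standard map has a robust homoclinic tangency.** This means that there is a compact hyperbolic basic set whose stable and unstable manifolds are tangent somewhere, and that the same holds for all nearby Hénon maps, conservative or not. In particular, it holds when the sine is replaced by a Taylor polynomial of high degree.

Robust tangencies were discovered by Newhouse [N], and Duarte [Dua] found them in the real standard map for large real $k$. In $\mathbb C^2$ they were first constructed by Buzzard [Bu], for polynomial automorphisms of high degree obtained by approximation. Further criteria are due to Biebler [Bi] and to Araújo and Moreira [AM]. Avila, Lyubich and Zhang have announced that robust tangencies appear near every non-persistent quadratic tangency of a dissipative map; see [Duj]. The complex results produce open sets of maps by construction or near a bifurcation. Our theorem applies to each member of a given family, however small $k$ is. The tangencies lie in $\mathbb C^2$, and we make no claim about the real plane.

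Our second result (Theorem 4.2) concerns all cosine Hénon maps. **In every nonconstant holomorphic family, homoclinic tangencies and bifurcations of periodic points are dense; if the family is dissipative, a generic member has infinitely many sinks.** For moderately dissipative polynomial automorphisms, tangencies are dense in the bifurcation locus [DL], but there are also open sets of stable maps. Here there are none. A family of endomorphisms of $\mathbb P^2$ without stable parameters was found by Bianchi and Taflin [BT].

Finally, we classify the points which escape superlinearly (Theorem 3.3). They lie on rays, which are now real hypersurfaces foliated by copies of $\mathbb C$, or on end leaves of rays. The rays have Hausdorff dimension $3$ and the end leaves have infinite volume (Theorem 7.1). We do not classify slower escaping orbits.

The common source of these results is simple. Under a cosine map, the preimage of a vertical line looks like a comb with almost horizontal teeth, and further preimages turn each tooth into a smaller comb. A Hénon map has one such pattern for the future and one for the past, and a tangency corresponds to a common point of the two patterns. If two combs cross, then so do some of their teeth. The work lies in repeating this forever while the angle of crossing, the ratio of scales and the orbit all remain under control. The scheme is in the spirit of the recurrence criterion of Moreira and Yoccoz [MY]. Our shadowing lemma is a version of the anti-integrable limit [AA], and the use of holomorphic motions to compare escaping sets is due to Rempe [Re].

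Section 2 contains the shadowing lemma, which is applied to escaping orbits in Section 3 and to homoclinic orbits in Section 4. In Section 5 we find a first crossing for the standard map, and in Section 6 we reproduce it at all scales. Dimension and volume are treated in Section 7.

**Notation.** A *Hénon map* is a map $H(z,w)=(f(z)-\delta w,z)$ with $f$ entire and $\delta\ne0$. We identify the orbit of the point $(z_1,z_0)$ with the corresponding solution of
$$z_{n+1}+\delta z_{n-1}=f(z_n),\tag{1}$$
and tangent vectors along this orbit with solutions of
$$\xi_{n+1}+\delta\xi_{n-1}=f'(z_n)\xi_n.\tag{2}$$
Reversing time replaces $(f,\delta)$ by $(f/\delta,1/\delta)$. A cosine Hénon map has
$$f(z)=E(z)+cz+b,\qquad E(z)=a(e^z+e^{-z}),$$
with parameter $\lambda=(a,b,c,\delta)$ and $a,\delta\neq0$. (Different nonzero coefficients of $e^z$ and $e^{-z}$ can be made equal by a translation.) The substitution $z=i(x-\pi/2)$ turns the standard map into the map with $\lambda=(ik/2,0,2,1)$.

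Let $\sigma(z)$ be the sign of $\operatorname{Re}z$, and let $P(z)=|a|e^{|\operatorname{Re}z|}$. For large $P(z)$,
$$E(z)=ae^{\sigma(z)z}+O(1/P(z)),\qquad f'(z)=\sigma(z)E(z)+O(1),\qquad f''(z)=O(P(z)).\tag{3}$$
The letters $C$ and $c_0$ denote large and small positive constants whose values may change.

## 2 Shadowing and Hyperbolicity

*We show that approximate orbits with large real parts lie close to true orbits.*

In this section $\lambda$ ranges over a compact set on which $a\ne0$; the value $\delta=0$ is allowed. The constant $K_0$ is large and depends only on this set.

**Lemma 2.1 (Shadowing).** *Let $J\subset\mathbb Z$ be a finite or infinite interval, and let $\zeta_n$ be given on $J$ and at its neighbors. Suppose that for all $n\in J$,*
$$P(\zeta_n)\ge K_0,\qquad \varepsilon_n:=\frac{|f(\zeta_n)-\zeta_{n+1}-\delta\zeta_{n-1}|}{P(\zeta_n)}\le\frac1{20}.$$
*Then there is a unique solution of (1) on $J$ which equals $\zeta$ at the neighbors of $J$ and has $|z_n-\zeta_n|\le1/10$. It satisfies*
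$$|z_n-\zeta_n|\le2\sup_{m\in J}2^{-|n-m|}\varepsilon_m,$$
*and it depends holomorphically on $\lambda$ and $\zeta$.*

*Proof.* On the polydisk $|z_n-\zeta_n|\le1/10$, consider the map
$$z_n\mapsto z_n-\frac{f(z_n)-z_{n+1}-\delta z_{n-1}}{f'(\zeta_n)}.$$
By (3), its derivative with respect to $z_n$ has modulus at most $1/8$, and those with respect to $z_{n\pm1}$ have modulus at most $1/100$. It moves $\zeta_n$ by at most $1.1\,\varepsilon_n$. Hence it is a contraction of the polydisk into itself, and the fixed point is holomorphic in the data. The numbers $d_n=|z_n-\zeta_n|$ satisfy $d_n\le1.3\,\varepsilon_n+\frac1{40}\max(d_{n-1},d_{n+1})$, which gives the estimate. □

**Lemma 2.2 (Hyperbolicity).** *Suppose that $P(z_n)\ge K_0/2$.*

*(a) If two sequences $z,z'$ satisfy (1) at $n$, and $d_m=|z_m-z_m'|$ has $d_n\le1$, then*
$$d_n\le5(d_{n+1}+|\delta|d_{n-1})/P(z_n)\le\tfrac12\max(d_{n-1},d_{n+1}).$$

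*(b) Every solution of (2) has $|\xi_n|\le\frac12\max(|\xi_{n-1}|,|\xi_{n+1}|)$. If $|\xi_{n-1}|\le|\xi_n|\ne0$, then $\xi_{n+1}/\xi_n=f'(z_n)+O(1)$.*

*Proof.* For (a), use (3) and the inequality $|e^u-1|\ge|u|/4$ for $|u|\le1$. Part (b) follows from $|f'(z_n)|\ge P(z_n)/2$. □

For $\delta\neq0$, part (b) and its time reversal give invariant cone fields. So a compact invariant set on which $P\ge K_0/2$ is hyperbolic of saddle type.

## 3 Dynamic Rays and Their End Leaves

*We compare every cosine Hénon map with one fixed cosine map, and transfer the classification of escaping points.*

Let $E_0(z)=\frac12\cosh z$, with orbits $\omega=(\omega_n)_{n\ge1}$. This map sends the unit disk, which contains both critical values, into itself. We use the following results.

- **(R1)** The escaping set of $E_0$ is the disjoint union of the dynamic rays and their escaping landing points. Rays are injective curves to $\infty$, each is mapped bijectively onto a ray, and each escaping landing point belongs to only one ray [RS, Theorems 4.1, 6.4, 6.8].
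- **(R2)** If $\omega_1$ is on a ray, then $\operatorname{Im}\omega_n=o(\operatorname{Re}\omega_n)$ [RS, Proposition 4.3].
- **(R3)** If $\omega$ escapes and $N$ is large, then every point $\omega_N'$ of the ray between $\omega_N$ and $\infty$ satisfies $|\operatorname{Re}\omega_n'|\ge|\operatorname{Re}\omega_n|-2$ and $|\operatorname{Im}(\omega_n'-\omega_n)|<3\pi$ for all $n\ge N$ [RS, Lemmas 2.3, 6.2].
- **(R4)** The union of the rays has Hausdorff dimension $1$ [RS, Theorem 7.1]; see also [S, Ba].

Fix a cosine Hénon map $H$ and a number $\ell$ with $e^\ell=4a$.

**Definition 3.1 (Leaves and Rays).** An orbit of $H$ or of $E_0$ *escapes superlinearly* if the ratios of consecutive terms tend to $\infty$. For such an orbit $\omega$ of $E_0$, the *leaf* $W(\omega)$ is the set of points $(z_1,z_0)$ with
$$z_n-\omega_n+\sigma(\omega_n)\ell\to0.$$
A *ray* of $H$ is the union of the leaves $W(\omega)$ for which $\omega_1$ lies on a given ray of $E_0$. If $\omega_1$ is the landing point of that ray, then $W(\omega)$ is the *end leaf* of the ray.

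By (R2), all points on rays of $E_0$ escape superlinearly. Let $X_K$ be the set of superlinearly escaping points $\omega_1$ with $|\omega_1|\ge K$ and $|\omega_{n+1}|\ge K|\omega_n|$ for all $n$.

**Lemma 3.2 (Local Leaves).** *Let $T>1$ and let $K$ be sufficiently large. For $\omega_1\in X_K$ and $|w|\le|\omega_2|/K$, there is a unique point $(\Phi(\omega_1,w),w)$ whose orbit satisfies $|z_n-\omega_n+\sigma(\omega_n)\ell|\le1/10$ for all $n\ge1$. This point lies in $W(\omega)$.*

*The function $\Phi$ is holomorphic and $1$-Lipschitz in $w$. For fixed $w$, it extends to a quasiconformal homeomorphism of the plane, and*
$$|\Phi(\omega_1,w)-\Phi(\omega_1',w)|\le2|\omega_1-\omega_1'|^{(T-1)/(T+1)}\qquad\text{if }|\omega_1-\omega_1'|\le1.$$

*Proof.* For $|\tau|\le T$, consider the parameter $(e^{\tau\ell}/4,\tau b,\tau c,\tau\delta)$. It gives $E_0$ for $\tau=0$ and $H$ for $\tau=1$. Put $\zeta_0=w$ and $\zeta_n=\omega_n-\sigma(\omega_n)\tau\ell$ for $n\geq1$. Then $P(\zeta_n)$ is comparable to $|\omega_{n+1}|$, and the errors $\varepsilon_n$ are $O(1/K)$ and tend to $0$.

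Lemma 2.1 gives a solution with $z_n-\zeta_n\to0$, whose first term $\Phi_\tau(\omega_1,w)$ is holomorphic in $\tau$ and $w$. Put $\Phi=\Phi_1$. The Lipschitz bound follows from Lemma 2.2(a).

We have $\Phi_0(\omega_1,w)=\omega_1$. If $\Phi_\tau(\omega_1,w)=\Phi_\tau(\omega_1',w)$, then the two solutions coincide, so $|\omega_n-\omega_n'|\le1/5$ for all $n$. Lemma 2.2(a) for $E_0$ then gives $\omega=\omega'$. Thus $\Phi_\tau(\cdot,w)$ is a holomorphic motion over $|\tau|<T$, and it extends quasiconformally by [Sł]. The last estimate follows from Harnack's inequality for the positive harmonic function $\tau\mapsto\log\bigl(2/|\Phi_\tau(\omega_1,w)-\Phi_\tau(\omega_1',w)|\bigr)$. □

**Theorem 3.3 (Classification of Superlinearly Escaping Points).**

1. *The set of superlinearly escaping points of $H$ is the union of the leaves. Two leaves coincide if their orbits $\omega$ eventually agree, and are disjoint otherwise. Each leaf is an injectively immersed copy of $\mathbb C$.*
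2. *Each superlinearly escaping point lies either on exactly one ray or on the end leaf of exactly one ray. It is joined to $\infty$ by an injective curve which, except possibly for its starting point, lies in this ray.*

*Proof.* Points on leaves clearly escape superlinearly. Conversely, let $(z_n)$ escape superlinearly. By (1), $P(z_n)/|z_{n+1}|\to1$. Hence the sequence $z_n+\sigma(z_n)\ell$ has errors $\varepsilon_n\to0$ for $E_0$, and by Lemma 2.1 it is asymptotic to an orbit of $E_0$. Since $E_0$ is surjective, this orbit can be extended back to $n=1$. By Lemma 2.2(a), asymptotic escaping orbits of $E_0$ eventually agree.

For large $N$, let $D_N$ be the graph of $\Phi(\omega_N,\cdot)$ over $|w|<|\omega_{N+1}|/K$. By uniqueness, $H$ maps $D_N$ into the part of $D_{N+1}$ that lies over the disk of half the radius, and $W(\omega)=\bigcup_NH^{1-N}(D_N)$. This is an increasing union of disks separated by annuli of definite modulus, so it is isomorphic to $\mathbb C$.

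The first claim in (2) now follows from (R1). For the second, let $(z_1,z_0)\in W(\omega)$, and let $A$ be the arc from $\omega_N$ to $\infty$ in (R3). For $\omega_N'\in A$ and $n\ge N$,
$$|\omega_{n+1}'|\ge c_0\max\bigl(e^{|\operatorname{Re}\omega_n'|},|\omega_{n+1}|\bigr),\qquad|\omega_n'|\le|\operatorname{Re}\omega_n'|+|\omega_n|+3\pi.$$
So if $N$ is large, then $A\subset X_K$ and $|z_{N-1}|\le|\omega'_{N+1}|/K$ throughout $A$. The required curve is $\omega_N'\mapsto H^{1-N}(\Phi(\omega_N',z_{N-1}),z_{N-1})$. □

## 4 Tangencies in Every Family

*Far from the origin, the invariant manifolds of a single saddle cycle become dense. We use this to create tangencies by arbitrarily small changes of the parameter.*

**Lemma 4.1 (Density of Invariant Manifolds).** *Fix a parameter $\lambda_*$ and a radius $\rho$. There are a neighborhood $U$ of $\lambda_*$ and a saddle cycle of period $3$, holomorphic in $\lambda\in U$, with the following property. Let $x,y\to\infty$ with $|x|=O(|\operatorname{Re}x|)$ and $|y|=O(|\operatorname{Re}y|)$. Then there are holomorphic functions of $\lambda\in U$ and $|z|<\rho$,*
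$$s_\lambda(z)=x-\sigma(x)\log\frac a{a_*}+o(1),\qquad u_\lambda(z)=y-\sigma(y)\log\frac{a\delta_*}{a_*\delta}+o(1),$$
*such that $(s_\lambda(z),z)$ lies in the stable manifold and $(z,u_\lambda(z))$ in the unstable manifold of the cycle. The error terms are uniform.*

*Proof.* Consider sequences of integers $j_n\ge0$ in which any three consecutive terms are distinct and neighbors differ by at most $2$. Put
$$h_n=MQ^{j_n},\qquad A_n=i(h_{n+1}-ch_n+\delta h_{n-1}).$$
Then $A_n/h_n$ is one of finitely many nonzero Laurent polynomials in $Q$. The same is true if the term with $h_{n+1}$ or with $h_{n-1}$ is dropped. Fix $Q>1$ and a small ball $U$ such that none of these polynomials vanishes on $\overline U$. Using a fixed branch of the logarithm for each of them, put
$$\zeta_n=\log(A_n/a)+2\pi i\lfloor h_n/2\pi\rfloor=ih_n+O(\log h_n).$$
Then $\varepsilon_n=O(h_n^{-1}\log h_n)$. Fix $M$ large. By Lemma 2.1, the periodic sequence $\dots,2,1,0,2,1,0,\dots$ gives the saddle cycle.

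Now put $W=a_*e^{\sigma(x)x}$, $\zeta_0=z$ and $\zeta_1=x-\sigma(x)\log(a/a_*)$. Choose a sign and integers $j,m$ such that $\zeta_2=\pm\log(iMQ^j/a)+2\pi im$ satisfies
$$|\operatorname{Re}\zeta_2|\ge|W|^{1/2},\qquad|\zeta_2-W|=O(|W|^{1/2}).$$
For $n\ge3$, define $\zeta_n$ as above from the sequence
$$(j_3,j_4,\dots)=(j,j-1,\dots,1,0,2,1,0,\dots),$$
dropping the term with $h_2$ from $A_3$. We have $\varepsilon_1=O(|W|^{-1/2})$, and $\varepsilon_2,\varepsilon_3=O(|W|/h_3)$ with $h_3\ge c_0\exp|W|^{1/2}$. Since $j\to\infty$, each fixed $\varepsilon_n$ tends to $0$.

Lemma 2.1 gives a solution with $s_\lambda(z):=z_1=\zeta_1+o(1)$. It converges to the cycle by Lemma 2.2(a). The function $u_\lambda$ is obtained in the same way in reversed time, with $(j_{-3},j_{-4},\dots)=(j',j'-1,\dots,3,2,0,1,2,0,1,\dots)$. □

**Theorem 4.2 (No Stable Families).** *Let $t\mapsto\lambda(t)$ be a nonconstant holomorphic family of cosine Hénon maps over a connected complex manifold.*

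1. *For a dense set of $t$, a saddle cycle of period $3$ has a non-persistent homoclinic tangency.*
2. *For a dense set of $t$, some cycle has a non-persistent multiplier which is a root of unity.*
3. *If $|\delta|<1$ throughout, then there are infinitely many attracting cycles for a residual set of $t$.*
4. *If $\delta\equiv1$, then there is an elliptic cycle for a dense set of $t$.*

*Proof.* Every open set contains a disk on which $\lambda$ is nonconstant, and it suffices to work in such a disk. After moving its center $t_*$ and shrinking it, we may assume that each critical point $z(t)$ of $f$ is holomorphic in $t$ and has constant multiplicity $\mu$. Put $v(t)=f(z(t))$, and indicate values at $t_*$ by a star.

Let $y\to\infty$ along a ray on which $\operatorname{Re}y\ne0$ and $\operatorname{Re}(\delta_*y)\ne0$, and put $x=v_*-\delta_*y$. Define
$$\psi(t)=v-v_*+\sigma(x)\log\frac a{a_*}+\sigma(y)\,\delta\log\frac{a\delta_*}{a_*\delta}.$$

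We claim that if $\delta$ is constant, then $\psi$ is nonconstant for some critical point. Otherwise, all differences of critical values are constant. Comparing $z(t)$ with $z(t)+2\pi i$ shows that $c$ is constant. The point $\pi i-z(t)$ is also critical, with value $2b+c\pi i-v$, so $v-b$ is constant. Differentiating gives $a'\cosh z(t)=0$. If $\cosh z(t)\equiv0$, then $c=\pm2ia$; so $a$ is constant in either case. Then $v$ and $b$ are constant as well, a contradiction.

Fix such a critical point, or any critical point if $\delta$ is nonconstant. Apply Lemma 4.1 with $\rho>|z(t_*)|+1$, and put
$$G_t(z)=f(z)-s_\lambda(z)-\delta u_\lambda(z).$$
Zeros of $G_t$ give homoclinic points, and multiple zeros give tangencies. For large $y$, the derivative $G_t'$ has exactly $\mu$ zeros near $z(t)$. The value of $G_t$ at each of them is
$$\psi(t)-(\delta-\delta_*)y+o(1).$$
The product $\Theta(t)$ of these values is holomorphic. If $\delta$ is constant, then $\Theta\to\psi^\mu$; otherwise $\Theta/y^\mu\to(\delta_*-\delta)^\mu$. By Hurwitz's theorem, $\Theta$ has an isolated zero arbitrarily close to $t_*$. This proves (1).

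Next, cut the two sequences of Lemma 4.1 far out in their periodic parts and join them. This gives a sequence on $\{1,\dots,N-1\}$ with boundary values $\zeta_0=\zeta_N=z$. Lemma 2.1 yields functions $z_1=s^N(z)$ and $z_{N-1}=u^N(z)$. By Lemma 2.2(a), they converge to $s_\lambda$ and $u_\lambda$ as both cuts tend to infinity. Hence the product $\Theta^N$ formed from $G^N=f-s^N-\delta u^N$ also has an isolated zero near $t_*$.

Zeros of $G^N_t$ give fixed points of $H^N$. Such a zero is multiple exactly when (2) has a nonzero solution of period $N$, because by Lemma 2.2(b) a solution of period $N$ is determined by $\xi_0$. Take a local branch of the curve $\{G_t^N(z)=0\}$ through a multiple zero. The eigenvalue $1$ of $DH^N$ does not persist along this branch, since $\Theta^N\not\equiv0$. This proves (2).

At the multiple zero, the other eigenvalue is $\delta^N$. If $|\delta|<1$, the open mapping theorem gives an attracting cycle at a nearby point of the branch. This cycle has a term close to $x$. So for each $m$, the parameters with an attracting cycle that leaves the ball of radius $m$ form an open dense set, and (3) follows. If $\delta\equiv1$, then the trace of $DH^N$ is nonconstant and takes the value $2$, so it takes values in $(-2,2)$. □

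*Remark.* The orbits in this proof become large as the change of parameter becomes small. The next two sections show that for the standard map, a single compact set is enough.

## 5 Critical Orbits of the Standard Map

*We introduce finite approximations to tangencies, and find one at which the patterns of past and future cross transversally.*

Fix $k\ne0$, so that $f(z)=E(z)+2z$ and $\delta=1$. A Hénon map $(\tilde f,\delta)$ is *$r$-close* to the standard map if $|\tilde f-f|\le e^{-r}$ on $|z|\le r+1$ and $|\delta-1|\le e^{-r}$. As long as an orbit of such a map stays in $|z|\le r$, the estimates (3) hold for $\tilde f$, and
$$z_{n+1}-2z_n+z_{n-1}=E(z_n)+O(1).\tag{4}$$
Lemmas 2.1 and 2.2, and Lemma 5.1 below, hold for $r$-close maps within this disk, with constants that do not depend on $r$. We drop the tilde.

Consider an orbit with $P(z_n)\ge K_0$ for $0<|n|<N$. Let $(\Lambda_n)_{n\ge0}$ and $(\Lambda_{-n})_{n\ge0}$ be the solutions of (2) with $\Lambda_0=0$ and $\Lambda_{\pm1}=1$. Let $\kappa_{\pm N}$ be the term $\xi_{\pm1}$ of the solution with $\xi_0=1$ and $\xi_{\pm N}=0$. Then
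$$\frac{\Lambda_{n+1}}{\Lambda_n}=f'(z_n)-\delta\frac{\Lambda_{n-1}}{\Lambda_n},\qquad\kappa_N=\frac{\delta}{f'(z_1)-\dfrac\delta{f'(z_2)-\cdots}}=\sum_{n=1}^{N-1}\frac{\delta^n}{\Lambda_n\Lambda_{n+1}},\tag{5}$$
and similarly in reversed time.

The orbit is *critical of depth $N$* if
$$f'(z_0)=\kappa_N+\delta\kappa_{-N},$$
that is, if a nonzero solution of (2) vanishes at both $N$ and $-N$. Its *slope* is $q_N=-\Lambda_{-N}/(\delta\Lambda_N)$. If $P(z_{\pm N})$ are also large, then
$$q_{N+1}=q_N\,\frac{\sigma(z_{-N})E(z_{-N})+O(1)}{\sigma(z_N)E(z_N)+O(1)}.\tag{6}$$

**Lemma 5.1 (Increasing the Depth).** *For every $R\ge1$ there are $K$ and $C$ with the following property. Let an orbit be critical of depth $N\ge2$, with*
$$|z_0|\le R,\qquad|f''(z_0)|\ge P(z_1)^{-1/2},\qquad1/R\le|q_N|\le R,\qquad P(z_n)\ge K\quad(0<|n|\le N).$$
*Put $\eta=\max(1/P(z_{N-1}),1/P(z_{1-N}))$. Then there is a holomorphic family of orbits $(z_n(w))$, $|w|\le R$, which are critical of depth $N+1$ and satisfy*
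$$z_N(w)=z_N+w,\qquad|z_{-N}(w)-z_{-N}-q_Nw|\le C\eta,\qquad|q_N(w)/q_N-1|\le C\eta,$$
$$|z_n(w)-z_n|\le C\eta\,(2^{|n|-N}+N2^{-N})\quad(0<|n|<N),\qquad|z_0(w)-z_0|\le C\eta N2^{-N}P(z_1)^{-1/2}.$$

*Proof.* Put $P_1=P(z_1)$. This is comparable to $P(z_{-1})$, because $z_1+\delta z_{-1}=f(z_0)$. Let $z$ range over the disk $D$ of radius $c_0P_1^{-1/2}$ about $z_0$, where $c_0$ is so small that $|f''-f''(z_0)|\le|f''(z_0)|/2$ on $D$. Let $x$ and $y$ range over the disks of radius $R^2+2$ about $z_N$ and $z_{-N}$.

Apply Lemma 2.1 to the given orbit on both sides of $0$, with boundary values $y,z,x$ at $-N,0,N$. We obtain solutions $\hat z_n$ with
$$d_n:=|\hat z_n-z_n|\le C\bigl(2^{-|n|}|z-z_0|/P_1+2^{|n|-N}\eta\bigr)\qquad(0<|n|<N).\tag{7}$$
The last term is absent if $(x,y)=(z_N,z_{-N})$. We mark the quantities of these solutions by hats. They form an orbit exactly when $G:=f(z)-\hat z_1-\delta\hat z_{-1}$ vanishes, and
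$$\partial_zG=f'(z)-\hat\kappa_N-\delta\hat\kappa_{-N},\qquad\partial_xG=-1/\hat\Lambda_N,\qquad\partial_yG=-\delta/\hat\Lambda_{-N}.$$

The two recursions in (5) are strong contractions, and $f''/f'$ is bounded at the points involved. Therefore
$$|\hat\Lambda_{\pm N}/\Lambda_{\pm N}-1|\le C\sum d_n,\qquad|\hat\kappa_{\pm N}-\kappa_{\pm N}|\le\frac C{P_1}\sum2^{-|n|}d_n.\tag{8}$$
The numbers $|\Lambda_N|$ and $|\Lambda_{-N}|$ are comparable, and both are at least $c_08^N\max(P_1,1/\eta)$. So $\Delta:=2^N/|\Lambda_N|^2$ satisfies
$$\Delta\le C2^{-N}\eta/P_1,\qquad\Delta|\Lambda_N|\le C\eta.$$
By (5), we also have $|\hat\kappa_{\pm(N+1)}-\hat\kappa_{\pm N}|\le C\Delta$.

The condition for depth $N+1$ reads $f'(z)-f'(z_0)=g$, where
$$g=\hat\kappa_{N+1}-\kappa_N+\delta(\hat\kappa_{-N-1}-\kappa_{-N}),\qquad|g|\le\frac C{P_1}\Bigl(\frac{|z-z_0|}{P_1}+N2^{-N}\eta\Bigr).$$
On $D$ we have $|f'(z)-f'(z_0)|\ge\frac12P_1^{-1/2}|z-z_0|$. By Rouché's theorem there is a unique solution $z=z(x,y)$ in $D$. It is holomorphic, and $|z-z_0|\le C\eta N2^{-N}P_1^{-1/2}$. With (7) and (8), this gives all the claimed estimates except the one for $z_{-N}(w)$.

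It remains to solve $\Theta(x,y):=G(z(x,y),x,y)=0$. At $z(x,y)$ we have $\partial_zG=O(\Delta)$, and the derivatives of $z(x,y)$ are bounded on a slightly smaller bidisk by Cauchy's estimate. Hence
$$\Lambda_N\,\partial_x\Theta=-1+O(\eta),\qquad\Lambda_N\,\partial_y\Theta=1/q_N+O(\eta).$$
At the center $(z_N,z_{-N})$, we have $|g|\le C|z-z_0|/P_1^2+C\Delta$, so $|z-z_0|\le CP_1^{1/2}\Delta$. Moreover $\partial_zG=O(1/P_1)$ on the segment from $z_0$ to $z$, and $G$ vanishes at $z_0$. So $\Theta=O(\Delta)$ at the center, and altogether
$$\Lambda_N\Theta(x,y)=-(x-z_N)+(y-z_{-N})/q_N+O(\eta).$$
For $x=z_N+w$, Rouché's theorem gives a unique zero $y=z_{-N}+q_Nw+O(\eta)$. □

A transversal crossing corresponds to a non-real slope. The following fact will produce one.

**Lemma 5.2 (Crossing of Exponentials).** *Let $X(w)=\alpha e^w$ and $Y(w)=\beta e^{-\rho w}$ with $\alpha,\beta,\rho\ne0$. If $\rho=-1$, assume that $\beta/\alpha\notin\mathbb R$. Then there is a point at which $|\operatorname{Re}X|=|\operatorname{Re}Y|\ne0$ and $Y'/X'\notin\mathbb R$.*

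*Proof.* If $\rho=-1$, then any zero of $\operatorname{Re}(X-Y)$ will do. So let $\rho\ne-1$. Then $q=Y'/X'$ is a nonconstant exponential, and it is real exactly on a discrete family of parallel lines.

Suppose that the claim fails, and let $Z_\pm=\{\operatorname{Re}(X\mp Y)=0\}$. Then $q$ is real at all points of $Z_\pm$ where $\operatorname{Re}X\ne0$. It is also real along any arc of $Z_\pm$ on which $\operatorname{Re}X$ vanishes, because $dX$ and $dY$ are imaginary there. Thus $Z_\pm$ lies in the family of parallel lines. In particular it has no branch points, which means that $q\ne\pm1$ on $Z_\pm$.

The set $Z_+$ is nonempty, so it contains one of these lines. Along this line, $(1-q)\,dX$ is imaginary, so $\operatorname{Re}X$ is constant. The image of a line under $X$ is a circle, a spiral or a ray from $0$, so this constant is $0$. Hence the line also lies in $Z_-$. But $q$ maps the line onto $(0,\infty)$ or $(-\infty,0)$, and so takes one of the values $\pm1$. This is a contradiction. □

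**Proposition 5.3 (A Transversal Crossing).** *There are $q_0\notin\mathbb R$, $N_0\in\{3,4\}$ and a sequence of orbits of the standard map, all critical of depth $N_0$, along which*

- *$z_0$ is bounded and $|f''(z_0)|\ge2P(z_1)^{-1/2}$;*
- *$P(z_n)\to\infty$ for $0<|n|\le N_0$, and $q_{N_0}\to q_0$;*
- *$|\operatorname{Re}z_{N_0}|=|\operatorname{Re}z_{-N_0}|\ge|\operatorname{Re}z_{\pm(N_0-1)}|$.*

*Proof.* We first find critical orbits of depth $N\in\{2,3\}$ with bounded $z_0$, with the stated bound on $f''(z_0)$, with $P(z_n)\to\infty$ for $0<|n|\le N$, and with the following property:

$(*)$ We have $\operatorname{Re}(z_N+z_{-N})=O(1)$, $\operatorname{Re}z_{\pm(N-1)}=o(P(z_N))$ and $q_N\to\rho\ne0$. If $\rho=-1$, then $E(z_{-N})/E(z_N)$ has a non-real limit.

*The case $k\neq\pm2$.* Let $z_c$ be a critical point of $f$. It is simple, since $f''(z_c)=2a\cosh z_c$ vanishes only for $k=\pm2$. Its critical value is $v=2(z_c-\coth z_c)$. Put $\rho=e^{-v}$.

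Let $\operatorname{Re}z_1\to+\infty$ and put $W=ae^{z_1}$. The condition for depth $2$ is
$$f'(z_0)=1/f'(z_1)+1/f'(f(z_0)-z_1).$$
By Rouché's theorem it has a solution $z_0=z_c+O(1/W)$. Then $z_{-1}=v-z_1+O(W^{-2})$, so $q_2\to\rho$ and
$$z_2=W+2z_1+O(1),\qquad z_2+z_{-2}=(1+\rho)W+2v-2z_c+o(1).$$
Let $W\to\infty$ with $\operatorname{Re}((1+\rho)W)=0$ and $\operatorname{Re}W\ge0$. Then $P(z_{\pm2})\ge c_0|W|^2$, which settles $(*)$ for $\rho\ne-1$.

If $\rho=-1$, then $E(z_{-2})/E(z_2)\to e^{2z_c}$. Suppose that this number is real. Then $\coth z_c$ is real, so $\operatorname{Im}2z_c=\operatorname{Im}v\equiv\pi \pmod{2\pi}$. Now $\operatorname{Re}v=0$ says that $\operatorname{Re}z_c=\tanh\operatorname{Re}z_c$. Hence $\operatorname{Re}z_c=0$ and $\cosh z_c=0$, which has been excluded.

*The case $k=\pm2$.* Here $|a|=1$, and the translation $t_n=z_n\mp\pi i/2$ turns (1) into
$$t_{n+1}+t_{n-1}=g(t_n),\qquad g(t)=2t-2\sinh t=-t^3/3+\cdots.$$
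The sums $u_n=t_n+t_{-n}$ satisfy $u_1=g(t_0)$ and $u_{n+1}=g(t_n)-g(t_n-u_n)-u_{n-1}$.

For $\operatorname{Re}t_1\to+\infty$, the condition for depth $2$ has a solution $t_0\sim\sqrt2\,e^{-t_1/2}$. Thus $|g''(t_0)|\sim2\sqrt2\,P(z_1)^{-1/2}$, and
$$u_1\sim-t_0^3/3,\qquad u_2\sim-4t_0/3,\qquad q_2=-1+O(u_1).$$
Since $t_2\sim-e^{t_1}$, we can choose $\operatorname{Im}t_1$ so that $\operatorname{Re}t_2=\frac12\operatorname{Re}t_1$. Then $|e^{t_2}u_2|$ is bounded away from $0$ and $\infty$.

Apply Lemma 5.1, where $\eta=O(e^{-\operatorname{Re}t_1})=o(u_2)$. On the resulting orbits of depth $3$,
$$u_2(w)\sim u_2,\qquad u_3(w)=-e^{t_2+w}u_2+o(1),\qquad q_3\to-1.$$
With bounded $w$ we can make $u_3$ tend to either of $1\pm i$. The two corresponding values of $e^{t_2+w}$ are asymptotically orthogonal, so for one of them $|\operatorname{Re}t_3|\ge c_0e^{\operatorname{Re}t_2}$. Along a subsequence, $E(z_{-3})/E(z_3)=-e^{\mp u_3}+o(1)$ has a non-real limit. This gives $(*)$ with $N=3$.

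*The last step.* Apply Lemma 5.1 to orbits satisfying $(*)$. Pass to a subsequence on which $\sigma=\sigma(z_N)$ is constant and, locally uniformly in $w$,
$$E(z_N(w))/P(z_N)\to X=\alpha e^{\sigma w},\qquad E(z_{-N}(w))/P(z_N)\to Y=\beta e^{-\sigma\rho w}.$$
By (4), the harmonic functions $\operatorname{Re}z_{\pm(N+1)}(w)/P(z_N)$ tend to $\operatorname{Re}X$ and $\operatorname{Re}Y$. By (6), $q_{N+1}\to-\rho Y/X=Y'/X'$.

Let $w_0$ be the point given by Lemma 5.2. Zeros of nonconstant harmonic functions persist under perturbation, so we have $|\operatorname{Re}z_{N+1}|=|\operatorname{Re}z_{-N-1}|$ at points $w\to w_0$. These real parts are comparable to $P(z_N)$. The proposition follows with $N_0=N+1$ and $q_0=Y'(w_0)/X'(w_0)$. □

## 6 Robust Tangencies

*We increase the depth indefinitely, keeping the slope in a compact set of non-real numbers and the orbit bounded.*

A *basic set* is a compact, transitive, locally maximal hyperbolic set.

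**Theorem 6.1 (Robust Tangencies of the Standard Map).** *For every $k\in\mathbb C\setminus\{0\}$, the standard map has a basic set $\mathcal B\subset\mathbb C^2$ with the following property. If $r$ is sufficiently large, then for every $r$-close Hénon map, the stable and unstable manifolds of the continuation of $\mathcal B$ have a tangency.*

**Overview.** At each step we choose $w$ in Lemma 5.1 so that $E(z_N)$ and $E(z_{-N})$ are almost purely imaginary. This keeps the next real parts small. The possible choices of $w$ approximate a lattice, within which we can control $|q_{N+1}|$. We are also free to choose the signs of $\operatorname{Im}E(z_{\pm N})$. At a few steps we use these signs to correct $\arg q_N$, and at the other steps to keep $\operatorname{Im}z_{\pm N}$ bounded.

We begin with the lattice.

**Lemma 6.2 (Matching of Scales).** *Let $q_0\notin\mathbb R$. There are $C_2>C_1\ge1$, $\varepsilon>0$ and $R_0$ with the following property. Let $\mathcal Q$ be the set of $q$ with $C_1\le|q|\le C_2$ whose argument is within $\varepsilon$ of $\arg q_0$ modulo $\pi$. Suppose that $q\in\mathcal Q$ or $|q-q_0|\le\varepsilon$, and that $\sigma,\tau\in\{\pm1\}$. Then every coset of the lattice*
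$$\Gamma_q=\{w:\operatorname{Im}w\in2\pi\mathbb Z,\ \operatorname{Im}(qw)\in2\pi\mathbb Z\}$$
*contains a point $w$ with $|w|\le R_0$ and*
$$10C_1\le|q|\exp\operatorname{Re}((\tau q-\sigma)w)\le C_2/10.$$

*Proof.* Put $\varphi(w)=\operatorname{Re}((\tau q-\sigma)w)$ and $\theta_0=\arg q_0$. For $q=q_0$ and each choice of signs, some lattice vector has $\varphi\ne0$. Let $B_0$ exceed the moduli of these values and the number $5\pi/|\sin\theta_0|$. Put $C_1=2/|\cos\theta_0|$, or $C_1=1$ if $\cos\theta_0=0$, and put $C_2=100e^{B_0}C_1$.

If $\varepsilon$ is small, then $\operatorname{Re}q\ne\pm1$ on $\mathcal Q$. For $q\in\mathcal Q$, the lattice vector $w_1=2\pi/\operatorname{Im}q$ therefore satisfies
$$0<|\varphi(w_1)|=2\pi\frac{|\tau\operatorname{Re}q-\sigma|}{|\operatorname{Im}q|}\le\frac{4\pi}{|\sin\arg q|}<B_0.$$
By compactness, for all $q$ under consideration there is a lattice vector of bounded length with $c_0\le|\varphi|<B_0$. Start from a bounded point of the coset. Adding a bounded multiple of this vector brings $\varphi$ into the required interval, which has length $B_0$. □

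*Proof of Theorem 6.1.* Take $q_0$ from Proposition 5.3 and apply Lemma 6.2. Fix $R>R_0+1$ so large that the bounds on $z_0$ and $q_N$ in Lemma 5.1 hold for all the orbits and slopes below. We then choose, in this order, a large integer $B$, a large number $L$, an orbit from Proposition 5.3, and $r$. Implied constants are independent of these four choices.

We take the orbit so far along the sequence that $P(z_n)\ge e^L$ for $0<|n|\le N_0$, that $L_{N_0}:=|\operatorname{Re}z_{N_0}|\ge L$, and that $q_{N_0}$ is very close to $q_0$.

Being critical of depth $N_0$ is the vanishing of a holomorphic function of $(z_1,z_0)$ which depends continuously on the map. This function does not vanish identically, since it is nonzero on the cycle of Lemma 4.1. By Hurwitz's theorem, if $r$ is large, then every $r$-close map has a critical orbit of depth $N_0$ as close to the chosen one as we wish. We start from this orbit.

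Put $L_{N+1}=\max(L,L_N/2)$. Let $e_N=-1$ if $B$ divides $N$, and $e_N=1$ otherwise.

*Step 1: the induction.* Suppose that we have a critical orbit of depth $N$ to which Lemmas 5.1 and 6.2 apply, with $|\operatorname{Re}z_{\pm N}|$ within $1/2$ of $L_N$ and $\operatorname{Re}z_{\pm(N-1)}=O(L_N)$. We claim that there is a $w$ with $|w|\le R$ such that
$$\operatorname{Re}z_{\pm(N+1)}(w)=e_{N+1}L_{N+1},\qquad C_1\le|q_{N+1}(w)|\le C_2,\tag{9}$$
and such that the two numbers $A_{\pm N}:=E(z_{\pm N}(w))$ have imaginary parts of prescribed signs.

By (4), $\operatorname{Re}z_{\pm(N+1)}(w)=\operatorname{Re}A_{\pm N}+O(L_N)$. Divide the two equations in (9) by $P(z_{\pm N})$. Up to errors that are uniformly small for large $L$, they become
$$\operatorname{Re}(\alpha e^{\sigma w})=0,\qquad\operatorname{Re}(\beta e^{\tau q_Nw})=0,$$
where $|\alpha|=|\beta|=1$, $\sigma=\sigma(z_N)$ and $\tau=\sigma(z_{-N})$. The solutions of this system with prescribed signs of the imaginary parts form a coset of $\Gamma_{q_N}$.

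Take the point of this coset given by Lemma 6.2. The two zero sets cross there at an angle bounded away from $0$. By the Poincaré–Miranda theorem, the exact equations have a solution nearby. The bounds on $|q_{N+1}|$ follow from (6), because $P(z_{-N})/P(z_N)\in[1/e,e]$.

The step at depth $N$ moves $z_{\pm N}$ by $O(1)$. By Lemma 5.1, all later steps together move $z_{\pm N}$ by $O(e^{-L})$. In total, $z_{\pm1}$ moves by $O(e^{-L})$ and $z_0$ by $O(e^{-L}P(z_1)^{-1/2})$. So the hypotheses of the induction persist, provided that we control the argument of $q_N$ and that the orbit stays in the disk $|z|\le r$.

*Step 2: the argument of the slope.* Let $\theta_N$ be the argument of $q_N$ modulo $\pi$, for the orbit of depth $N$. We have $\operatorname{Re}A_{\pm N}=O(L_N)$, while $|\operatorname{Im}A_{\pm N}|$ is comparable to $e^{L_N}$. By (6) and Lemma 5.1,
$$\theta_{N+1}-\theta_N=\frac{\operatorname{Re}A_N}{\operatorname{Im}A_N}-\frac{\operatorname{Re}A_{-N}}{\operatorname{Im}A_{-N}}+O(\eta+e^{-L_N}).\tag{10}$$
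Here $\eta\le e^{-L}$ for $N=N_0$, and $\eta=O(e^{-L_{N-1}})$ afterwards. Until $L_N$ has reached $L$, these changes add up to $O(Le^{-L})$, and we choose the signs arbitrarily.

After that, (4) gives
$$\operatorname{Re}A_{\pm N}=(e_{N+1}-2e_N+e_{N-1})L+O(1).$$
Call a step *special* if $N\equiv-1,0,1\pmod B$, and *free* otherwise. A free step changes $\theta_N$ by $O(e^{-L})$. At a special step, both fractions in (10) have modulus comparable to $Le^{-L}$, and their signs are ours to choose.

In each group of three special steps, choose the signs so that all six terms move $\theta_N$ in the same direction, towards $\arg q_0$. For $L$ large compared with $B$, this outweighs the total error $O(Be^{-L})$ of a block of $B$ steps. Hence $\theta_N$ stays within $\varepsilon$ of $\arg q_0$, and $q_N\in\mathcal Q$ for all $N>N_0$.

*Step 3: the imaginary parts.* We treat positive times; negative times are treated in the same way, with their own signs. Put $v_N=\operatorname{Im}(z_N-z_{N-1})$. Once $L_N=L$, equation (4) gives $v_{N+1}-v_N=\operatorname{Im}A_N+O(1)$. The modulus of this increment lies in an interval $[m,m']$, where $m$ and $m'$ are comparable to $e^L$. The corrections of size $O(1)$ from Step 1 are negligible on this scale.

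Choose $B$ such that $(B-3)m\ge5m'$. At each free step, choose the sign that moves $v_N$ towards the target $-10m'\operatorname{sign}(\operatorname{Im}z_N)$.

If $v_N$ stays on one side of the target during a whole block, then it approaches the target by at least $2m'$. Once it has crossed the target, it stays within $5m'$ of it for as long as the target is unchanged. So $v_N$ is bounded, and $|\operatorname{Im}z_N|$ decreases whenever $\operatorname{Im}z_N$ has kept its sign for longer than a certain bounded time.

It follows that the whole construction takes place in a disk whose radius depends only on $B$, $L$ and the initial orbit. We choose $r$ larger than this radius, and the induction continues forever.

*Step 4: the limit.* By Step 1, the orbits converge termwise to a bounded orbit, with $|\operatorname{Re}z_n|=L+O(1)$ for large $|n|$. The orbit of depth $N$ carries a solution of (2) with $\xi_0=1$ and $\xi_{\pm N}=0$. By Lemma 2.2(b), this solution satisfies $|\xi_n|\le2^{-|n|}$ for $|n|\le N$. Therefore the limit orbit carries a nonzero tangent vector which decays in both time directions.

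*Step 5: the basic set.* Fix a large constant $R'$. Call a sequence $(\sigma_n,s_n)\in\{\pm1\}\times\mathbb Z$ *admissible* if $|s_n|\le S$ and the second differences $m_n=s_{n+1}-2s_n+s_{n-1}$ satisfy $e^{L-R'}\le|m_n|\le e^{L+R'}$. These sequences form a subshift of finite type. Put
$$\zeta_n=\sigma_n\log(2\pi im_n/a)+2\pi is_n,$$
with a fixed branch of the logarithm for each sign of $m_n$. If $r$ is large compared with $S$, then the errors are $O(Le^{-L})$. By Lemmas 2.1 and 2.2, shadowing embeds the subshift as a hyperbolic set which depends continuously on the map. This set is locally maximal by the uniqueness in Lemma 2.1.

Along both tails of the limit orbit, $\operatorname{Re}E(z_n)=O(L)$. Define $s_n$ by the branch of the logarithm on which $z_n$ lies. Then (4) gives $E(z_n)=2\pi im_n+O(L)$, and hence $z_n=\zeta_n+O(Le^{-L})$. So both tails follow admissible sequences with $|s_n|\le S_0$, where $S_0$ is given by Step 3.

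Any pair $(s_{n-1},s_n)$ can be joined to any other pair by admissible second differences. Indeed, this is possible with second differences in $\{-1,0,1\}$, in a number of steps divisible by $4$. Adding the block $(m,-m,-m,m)$ with $m=\lfloor e^L\rfloor$ to each group of four steps does not change the result. So for large $S$, all pairs with entries bounded by $S_0$ lie in one irreducible component of the subshift. Let $\mathcal B$ be the corresponding basic set, and increase $r$ if necessary.

By Lemma 2.2(a), the limit orbit is asymptotic to an orbit in $\mathcal B$ in each time direction. The vector from Step 4 is tangent to both the stable and the unstable manifold. □

**Corollary 6.3 (Polynomial Examples).** *Let $k\ne0$, and let $\sin_d$ be the Taylor polynomial of degree $d$ of the sine. If $d$ is sufficiently large and $\delta$ is sufficiently close to $1$, then the map*
$$(x,y)\mapsto(2x+k\sin_dx-\delta y,\;x)$$
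*has a basic set with a homoclinic tangency that is robust among Hénon maps.*

*Proof.* In the coordinate $z=i(x-\pi/2)$, these maps converge to the standard map locally uniformly. □

## 7 Epilogue: Hausdorff Dimension

**Theorem 7.1 (Dimension Paradox in $\mathbb C^2$).** *For every cosine Hénon map, the union of all rays has Hausdorff dimension $3$, while the union of their end leaves has infinite four-dimensional Lebesgue measure.*

*Proof.* By the proof of Theorem 3.3, each ray contains a continuous injective image of the product of an arc and a disk. So its dimension is at least $3$.

For the upper bound, fix $T>1$, put $\alpha=(T-1)/(T+1)$, and take $K$ from Lemma 3.2. The rays are covered by countably many iterated preimages of the sets
$$\{(\Phi(\omega_1,w),w):\ \omega_1\in X_K\text{ on a ray of }E_0,\ |\omega_2|\ge K\rho,\ |w|\le\rho\},\qquad\rho\in\mathbb N.$$
Let $d>1$. By (R4), the points $\omega_1$ can be covered by sets of small diameters $r_i$ with $\sum r_i^d$ arbitrarily small. By Lemma 3.2, the part corresponding to the $i$-th set lies within distance $2r_i^\alpha$ of a Lipschitz graph over a disk. It is therefore covered by $O(r_i^{-2\alpha})$ balls of radius $O(r_i^\alpha)$. So the dimension is at most $2+d/\alpha$, and this tends to $3$ as $d\to1$ and $T\to\infty$.

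To find points on end leaves, we recall McMullen's argument [McM]. Tile the plane by closed unit squares, and let $x(Q)$ be the distance of a square $Q$ from the imaginary axis. If $x=x(Q)$ is large, then $E_0(Q)$ has area comparable to $e^{2x}$ and perimeter comparable to $e^x$. The squares $Q'\subset E_0(Q)$ with $x(Q')\ge2x$ cover all but a fraction $O(xe^{-x})$ of it.

By Koebe's theorem, inverse branches along chains of such squares have uniformly bounded distortion. The lost fractions are summable. So if the first square lies far out on the real axis, the points that follow an infinite chain form a compact set $Y$ of positive area. We have $Y\subset X_K$, because $|\omega_{n+2}/\omega_{n+1}|$ is comparable to $\exp(|\operatorname{Re}\omega_{n+1}|-|\operatorname{Re}\omega_n|)$.

Quasiconformal maps preserve sets of positive area, so $\Phi(Y,w)$ has positive area for each $|w|\le1$. By Fubini's theorem, the superlinearly escaping set of $H$ has positive volume. This set is invariant, and $H$ multiplies volume by $|\delta|^2$. So its volume is infinite if $|\delta|\ne1$. If $|\delta|=1$, finite volume would contradict the Poincaré recurrence theorem.

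The rays have volume zero. By Theorem 3.3, the entire volume lies on the end leaves. □

For the standard map, two natural questions remain. We do not know whether almost every point of $\mathbb C^2$ escapes. Nor does our method decide whether, for every real $k\ne0$, a robust tangency can be found in the real plane.
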